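\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\pp}{\mathbf{p}}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{dfn}[thm]{Definition}

\title[Finite energy solutions of supercritical wave equations]{Uniqueness of finite energy solutions for supercritical wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{semilinear wave equation, energy-supercritical nonlinearity, weak solution, unconditional uniqueness, scattering}
\subjclass[2020]{35L71, 35A02, 35L15, 35P25}

\begin{document}

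\begin{abstract}
We consider defocusing wave equations in three space dimensions whose nonlinearity grows faster than the energy-critical fifth power.
For a class of such equations, which includes $\Box u+u^5\log^\gamma(e+u^2)=0$ with small $\gamma>0$, we prove that Segal's finite energy weak solutions are unique.
We assume no symmetry, no smallness, no additional regularity and no energy inequality.
The solutions conserve energy and depend continuously on their initial data.

In the logarithmic case we also prove that every finite energy solution scatters, and that the scattering data identify the space of solutions homeomorphically with the energy space of the free wave equation.
\end{abstract}

\maketitle

\section*{Introduction}

The subject of this paper is the initial value problem for the equation
\begin{equation}\label{eq:NLW}
\Box u+F'(u)=0,\qquad \Box=\partial_t^2-\Delta,
\end{equation}
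for real functions on Minkowski space $\R^{1+3}$, with a potential $F\ge0$.
The natural initial data are those of finite energy
\[
\int_{\R^3}\Big(\tfrac12|\partial_tu|^2+\tfrac12|\na u|^2+F(u)\Big)dx .
\]
It has been known since the work of Segal \cite{Se63}, Lions \cite{Li69} and Strauss \cite{St70} that such data have global weak solutions, essentially regardless of the growth of $F$.
These solutions come from a compactness argument.
It does not tell us whether they are unique, or whether they conserve energy.

What is known about these two questions depends on how $F(u)$ compares with $u^6$.
For subcritical powers they were settled by Ginibre and Velo \cite{GV85}.
In the critical case $F'(u)=u^5$ there is exactly one solution with finite Strichartz norms \cite{Ka94,SS94}.
Uniqueness also holds among solutions satisfying local energy inequalities \cite{MP06}; see \cite{Pl03} for higher dimensions.
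Without a side condition the critical case is listed as open in \cite{Ta06} and, recently, in \cite{MLS26}.

In the supercritical case, where $F(u)/u^6$ is unbounded, the available results need more regular data.
A smooth solution, as long as it exists, is the only weak solution with its data which satisfies the energy inequality \cite{Str06,MM13}.
Global smooth solutions exist for $F'(u)=u^5\log(2+u^2)$ under radial symmetry \cite{Ta07}, for logarithmically supercritical equations under partial symmetry \cite{BD18}, and without symmetry if $u^5$ is multiplied by a small power of $\log\log u$ \cite{Ro09}.
See also \cite{CH23}.
Near the energy space the known results point towards instability \cite{Le05,IMM11}.
We are not aware of any supercritical nonlinearity for which uniqueness or conservation of energy has been established for all data of finite energy.

We prove both for a class of supercritical potentials (Theorem~\ref{thm:Cauchy}).
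The model is
\begin{equation}\label{eq:model}
F'(u)=u^5\log^\gamma(e+u^2)
\end{equation}
with $\gamma>0$ below an absolute constant.
Uniqueness holds among all distributional solutions of locally bounded energy, and the solutions form a continuous flow on the space of finite energy data.
The class contains the critical potential, but also potentials which reach any prescribed power growth along a sequence of amplitudes (Example~\ref{ex:power}).
For \eqref{eq:model} we show in addition that all finite energy solutions scatter in the energy norm, and that every free wave of finite energy is the asymptote of exactly one of them (Theorem~\ref{thm:scattering}).
The admissible exponent $\gamma$ is small and we do not compute it.
Neither $\gamma=1$ nor the pure powers beyond the fifth are covered.

The proof never estimates the difference of two weak solutions directly.
We truncate $F$ at amplitude $R$ and regard a weak solution as an approximate solution of the truncated equation.
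In a Sobolev space of order below $-1$ the error is $O(R^{-1/2})$.
In the corresponding norm the truncated flow turns out to have Lipschitz constant $R^{o(1)}$.
Every weak solution is therefore the limit of one and the same sequence of approximations.

The method is adapted from the linear theory of B\"ar and Tagne Wafo \cite{BT15}, which builds on \cite{Ho90}.
They solve the characteristic initial value problem by multiplying the source with the characteristic function of one side of a Lipschitz hypersurface, which may be lightlike, without leaving the class of finite energy sections.
They show that the space of finite energy solutions is the same for all time functions.
And they have the energy estimate at every real Sobolev order, so that uniqueness can be proved below the regularity of the solution.
We use the first idea to isolate regions where the equation is almost linear (Lemma~\ref{lem:cut}) and the second to lower the energy by a change of inertial frame (Lemma~\ref{lem:shell}).
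The third is the basis of the stability estimate (Theorem~\ref{thm:stability}).

To control the Lipschitz constant we need a spacetime bound for the truncated equations which is polynomial in the strength of the nonlinearity.
For the quintic equation the bound of \cite{BG99} is not explicit, and that of \cite{Ta06}, where polynomial growth is tentatively conjectured, is exponential.
We therefore prove the required estimate in full (Theorem~\ref{thm:spacetime}).
Its proof uses a Morawetz multiplier of the type introduced by Nakanishi \cite{Na99}, induction on the energy in the sense of Bourgain \cite{Bo99}, and Lorentz transformations to remove momentum as in \cite{KM08}.
That quantitative critical bounds reach slightly into the supercritical range is the idea of \cite{Ta07,Ro09}.
The telescoping argument in Theorem~\ref{thm:stability} is a version of the error formula for Lipschitz semigroups \cite{Br00}.
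A related comparison of weak and strong solutions is used in \cite{CHS26} for the energy-critical Schr\"odinger equation.

Section~1 fixes the function spaces and introduces the truncated potentials.
Section~2 contains the spacetime estimate and Section~3 the stability estimate.
We apply them to the Cauchy problem in Section~4 and to the scattering problem in Section~5.
A lemma on measures needed in Section~2 is proved in the appendix.

\section{Preliminaries}

We fix a number $q\ge6$ and put
\[
p:=2q,\qquad p':=\frac{p}{p-1},\qquad \sigma:=\frac32-\frac3p\in\Big[\frac54,\frac32\Big).
\]
Function spaces without a specified domain are taken over $\R^3$, and $L^\alpha L^\beta$ stands for $L^\alpha_tL^\beta_x$.
By the Sobolev embedding theorem, $H^\sigma\subset L^p$ and $L^{p'}\subset H^{-\sigma}$.

\subsection{The linear equation}
Let $\dot H^1:=\{v\in L^6\mid\na v\in L^2\}$ and $\EE:=\dot H^1\times L^2$.
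For $a=(a^0,a^1)\in\EE$ we use the two norms
\[
\|a\|^2:=\|\na a^0\|_{L^2}^2+\|a^1\|_{L^2}^2,\qquad
\|a\|_*^2:=\|\na a^0\|_{H^{-\sigma}}^2+\|a^1\|_{H^{-\sigma}}^2 .
\]
Closed balls of $\EE$ are weakly compact.
Hence they are complete for $\|\cdot\|_*$, and within such a ball convergence for $\|\cdot\|_*$ implies weak convergence.
Weak convergence in $\EE$ implies convergence of the first components in $L^2_\loc$.

We write $u[t]:=(u(t),\partial_tu(t))$.
The group $U(t)$ of the free wave equation is isometric for both norms.
If $y[\cdot]$ is weakly continuous in $\EE$ and $\Box y\in L^1H^{-\sigma}$, then the energy estimate for $(1-\Delta)^{-\sigma/2}y$ reads
\begin{equation}\label{eq:energy}
\|y[t_1]\|_*\le\|y[t_0]\|_*+\Big|\int_{t_0}^{t_1}\|\Box y(t)\|_{H^{-\sigma}}\,dt\Big| .
\end{equation}
We also use the Strichartz estimate \cite{GV95,So08}: on any time interval containing $t_0$,
\begin{equation}\label{eq:Strichartz}
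\|y\|_{L^3L^{18}}+\|y\|_{L^4L^{12}}+\|y\|_{L^5L^{10}}+\sup_t\|y[t]\|\le C\big(\|y[t_0]\|+\|\Box y\|_{L^1L^2}\big).
\end{equation}

\begin{lem}\label{lem:product}
For $V\in W^{1,3/2}$ and $y\in\dot H^1$ we have
\[
\|Vy\|_{H^{-\sigma}}\le C\|\na V\|_{L^{3/2}}\|\na y\|_{H^{-\sigma}} .
\]
\end{lem}

\begin{proof}
By Sobolev embedding, $\|V\|_{L^3}+\|V\|_{\dot H^{1/2}}\le C\|\na V\|_{L^{3/2}}$.
Split $y=y_1+y_2$ into frequencies $|\xi|\le1$ and $|\xi|>1$.
Then $\|y_1\|_{L^6}+\|y_2\|_{\dot H^{1-\sigma}}\le C\|\na y\|_{H^{-\sigma}}$.
The first part satisfies $\|Vy_1\|_{L^2}\le\|V\|_{L^3}\|y_1\|_{L^6}$.

For the second part recall that multiplication is continuous from $\dot H^{s_1}\times\dot H^{s_2}$ to $\dot H^{s_1+s_2-3/2}$ if $|s_1|,|s_2|<3/2$ and $s_1+s_2>0$, see \cite[Cor.~2.55]{BCD11}.
For a test function $\varphi$ this gives
\[
\Big|\int Vy_2\varphi\,dx\Big|\le\|y_2\|_{\dot H^{1-\sigma}}\|V\varphi\|_{\dot H^{\sigma-1}}\le C\|y_2\|_{\dot H^{1-\sigma}}\|V\|_{\dot H^{1/2}}\|\varphi\|_{H^\sigma}.\qedhere
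\]
\end{proof}

\subsection{Potentials and weak solutions}

\begin{dfn}
A function $F\in C^\infty(\R)$ is an \emph{admissible potential} if $F(s)=O(s^6)$ as $s\to0$ and
\begin{equation}\label{eq:adm}
0\le4F(s)\le sF'(s)\le qF(s)\qquad\text{for all }s\in\R .
\end{equation}
Its \emph{strength} at amplitude $R$ is
\[
K(R):=1+\sup_{0<|s|\le R}\frac{|F'''(s)|}{|s|^3}.
\]
\end{dfn}

Integration gives $|F^{(k)}(s)|\le K(R)|s|^{6-k}$ for $|s|\le R$ and $0\le k\le3$.
By \eqref{eq:adm}, $F(s)/s^4$ is nondecreasing in $|s|$ on each half-line, and $F(s)\le C|s|^q$ for $|s|\ge1$.
We put
\[
E_F(a):=\tfrac12\|a\|^2+\int F(a^0)\,dx,\qquad \EE_F:=\{a\in\EE\mid E_F(a)<\infty\},
\]
and give $\EE_F$ the metric $\|a-b\|+\|F(a^0)-F(b^0)\|_{L^1}$.

\begin{dfn}
A \emph{weak solution} of \eqref{eq:NLW} on an interval $I$ is a function $u$ with
\[
u\in L^\infty_\loc(I,\dot H^1),\qquad \partial_tu\in L^\infty_\loc(I,L^2),\qquad F(u)\in L^\infty_\loc(I,L^1)
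\]
which satisfies \eqref{eq:NLW} in the sense of distributions.
\end{dfn}

This makes sense because $|F'(s)|\le C(|s|^5+F(s))$.
The equation shows that $\partial_t^2u\in L^\infty_\loc(I,\dot H^{-1}+L^1)$.
Hence $u[\cdot]$ has a weakly continuous representative in $\EE$, which we always use.
By Fatou's lemma, an almost everywhere bound on $E_F(u[t])$ then holds for every $t$.

\subsection{Truncation}

\begin{dfn}
Let $K\ge1$.
An admissible potential $G$ is \emph{$K$-tame} if $|G'''(s)|\le K|s|^3$ for all $s$ and $G(s)/s^4$ is locally constant for large $|s|$.
\end{dfn}

For tame $G$ we have $G''(s)=O(s^2)$ on $\R$, so $v\mapsto G'(v)$ is Lipschitz from bounded subsets of $L^6$ to $L^2$.
Thus the classical theory of the cubic equation applies to $\Box v+G'(v)=0$, see \cite{Jo61,So08}.
Each $a\in\EE$ has a unique solution with $v[\cdot]\in C(\R,\EE)$ and $v[0]=a$.
We write $v[t]=\Phi^G_ta$.
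This flow is continuous, conserves $E_G$ and has propagation speed at most one.
Smooth compactly supported data have smooth solutions, which we call \emph{classical}.

Now let $F$ be admissible and put $H(s):=F(s)/s^4$.
Choose an odd smooth function $\theta$ which is nondecreasing and concave on $[0,\infty)$, equal to the identity on $[0,\frac12]$, and constant on $[1,\infty)$.
For $R\ge2$ define
\[
\theta_R(s):=R\,\theta(s/R),\qquad F_R(s):=s^4H(\theta_R(s)),\qquad F_\infty:=F .
\]
We abbreviate $E_R:=E_{F_R}$ and $\Phi^R:=\Phi^{F_R}$.

\begin{lem}\label{lem:trunc}
For finite $R$ the potential $F_R$ is $CK(R)$-tame, where $C$ is absolute.
It agrees with $F$ on $[-R/2,R/2]$.
For $R\le R'\le\infty$ we have $F_R\le F_{R'}$ and
\begin{equation}\label{eq:defect}
|F_{R'}'(s)-F_R'(s)|\le C_F\,R^{-1/2}F_{R'}(s)^{1/p'} .
\end{equation}
\end{lem}

\begin{proof}
By concavity, $0\le s\theta_R'(s)/\theta_R(s)\le1$, and $|\theta_R(s)|$ increases with $R$ to $|s|$.
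Together with $0\le sH'(s)\le(q-4)H(s)$ this gives \eqref{eq:adm} for $F_R$ and the monotonicity in $R$.
For $0<|s|\le R$ and $k\le3$ we have $|H^{(k)}(s)|\le CK(R)|s|^{2-k}$.
For $|s|\ge R/2$ we have $R/2\le|\theta_R(s)|\le R$ and $|\theta_R^{(k)}(s)|\le CR|s|^{-k}$.
The chain rule yields $|F_R'''(s)|\le CK(R)|s|^3$.

The left hand side of \eqref{eq:defect} vanishes for $|s|\le R/2$.
For $|s|>R/2$ it is at most $2qF_{R'}(s)/|s|$, and $F_{R'}(s)^{1/p}\le F(s)^{1/p}\le C_F|s|^{1/2}$.
\end{proof}

\begin{lem}\label{lem:lsc}
Let $a_n\to a$ weakly in $\EE$ and let $R_n\to\infty$, where $R_n=\infty$ is allowed.
Then $E_F(a)\le\liminf E_{R_n}(a_n)$.
If $E_{R_n}(a_n)\to E_F(a)<\infty$, then $\|a_n-a\|\to0$ and $F_{R_n}(a_n^0)\to F(a^0)$ in $L^1$.
\end{lem}

\begin{proof}
The norm is weakly lower semicontinuous.
Moreover, $F_{R_n}(a_n^0)\to F(a^0)$ locally in measure, so Fatou's lemma applies to the potential energy.
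If the total energies converge, then both parts converge separately.
Convergence of the norms gives strong convergence in $\EE$, and Scheff\'e's lemma gives convergence in $L^1$.
\end{proof}

\section{The spacetime estimate}

In this section all constants depend on $q$ only.

\begin{thm}[Spacetime estimate]\label{thm:spacetime}
There are constants $C$ and $N$ such that every solution $v$ of $\Box v+G'(v)=0$ with $K$-tame $G$ and energy at most $E$ satisfies
\[
\|v\|_{L^3(\R,L^{18})}\le C(K+E)^N .
\]
\end{thm}

The function $K^{1/4}v$ solves the equation for the $1$-tame potential $K^{1/2}G(K^{-1/4}s)$ and has energy at most $K^{1/2}E$.
So we may assume $K=1$.
By continuity of the flow and Fatou's lemma we may also assume that $v$ is classical.
We make both assumptions for the rest of the section and put
\[
M(E):=\sup\int_{\R^{1+3}}v^8\,dz\in[0,\infty],
\]
where the supremum runs over all $1$-tame $G$ and all classical solutions of energy at most $E$.

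For $z=(t,x)$ write $r=|x|$, $\lambda=(t^2+r^2)^{1/2}$ and $|z|_1=|t|+r$.
We use the dyadic shells
\[
A_j:=\{2^j\le|z|_1<2^{j+1}\},\qquad A_j^*:=A_{j-1}\cup A_j\cup A_{j+1},\qquad j\in\Z .
\]

\subsection{The Morawetz density}
For $n\in\R^3$ with $|n|\le1$, the quadratic form
\[
Q_n(\alpha,\beta):=\tfrac12\alpha^2+\tfrac12|\beta|^2+\alpha\,n\cdot\beta
\]
on $\R\times\R^3$ is nonnegative.
Put $\nu(z):=2tx/\lambda^2$, so that $|\nu|\le1$, and
\[
Dv:=\na v+\frac{x}{r^2}v,\qquad \DD:=Q_\nu(\partial_tv,Dv)+G(v)+\frac{v^2}{r^2}.
\]

\begin{lem}\label{lem:Morawetz}
Let $v$ have energy at most $E$.
Then
\begin{equation}\label{eq:Mor1}
\int_{\R^{1+3}}\frac{\DD}{\lambda}\,dz\le CE .
\end{equation}
If $A=A_j\cup\dots\cup A_{j'}$ and $A^*=A_j^*\cup\dots\cup A_{j'}^*$, then
\begin{equation}\label{eq:Mor2}
\sup_t\int_{\{x\mid(t,x)\in A\}}G(v)\,dx\le C\int_{A^*}\frac{\DD}{\lambda}\,dz .
\end{equation}
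\end{lem}

\begin{proof}
a)
In polar coordinates $x=r\omega$, the function $\psi=rv$ satisfies $\psi_{tt}-\psi_{rr}=r^{-2}\Delta_\omega\psi-rG'(v)$.
Define functions of $(t,r)$ by
\begin{gather*}
P_\pm:=\tfrac14\int_{S^2}(\psi_t\pm\psi_r)^2d\omega,\qquad
W:=\int_{S^2}\Big(\tfrac12|\na_\omega v|^2+r^2G(v)\Big)d\omega,\\
Z:=r^2\int_{S^2}\big(vG'(v)-4G(v)\big)d\omega .
\end{gather*}
By \eqref{eq:adm}, $0\le Z\le(q-4)W$.
Multiplying the equation by $\psi_t\pm\psi_r$ and integrating over $S^2$ we find
\[
2(\partial_t\mp\partial_r)P_\pm+(\partial_t\pm\partial_r)W=\mp\frac{2W+Z}{r}.
\]
For $e:=P_++P_-+W$, $m:=P_--P_+$ and $\pi:=P_++P_--W$ this means
\begin{equation}\label{eq:balance}
\partial_te+\partial_rm=0,\qquad \partial_tm+\partial_r\pi=\frac{2W+Z}{r}.
\end{equation}
We have $|m|,|\pi|\le e$ and $m(t,0)=0$.
Since $\psi_r^2=r^2v_r^2+\partial_r(rv^2)$, the integral $\int_0^\infty e\,dr$ is the energy of $v$.
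Put
\[
\Gamma:=\lambda^2e-2trm=(t+r)^2P_++(t-r)^2P_-+\lambda^2W .
\]
Then
\begin{equation}\label{eq:Gamma}
\frac{\Gamma}{\lambda^2}=r^2\int_{S^2}\big(Q_\nu(\partial_tv,Dv)+G(v)\big)d\omega,\qquad
(|t|-r)^2\int_{S^2}(\psi_t^2+\psi_r^2)\,d\omega\le2\Gamma .
\end{equation}

b)
From \eqref{eq:balance} we compute
\[
\partial_t\frac{te+rm}{\lambda}+\partial_r\frac{tm+r\pi}{\lambda}
=\frac{\Gamma+2r^2W}{\lambda^3}+\frac Z\lambda\ge\frac{\Gamma}{\lambda^3}.
\]
Integrate over $[-T,T]\times[\eps,\infty)$.
The boundary term at $r=\eps$ tends to zero with $\eps$, by dominated convergence.
Hence
\begin{equation}\label{eq:GammaInt}
\iint\lambda^{-3}\,\Gamma\,dr\,dt\le2\sqrt2\,E .
\end{equation}
By \eqref{eq:Gamma} this bounds the first two terms of $\DD$ in \eqref{eq:Mor1}.

The third term contributes $\iiint r^{-2}\lambda^{-1}\psi^2\,d\omega\,dr\,dt$.
For fixed $t$ and $\omega$, integration by parts gives
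\[
\int_0^{|t|}\frac{\psi^2}{r^2}\,dr=2\int_0^{|t|}\Big(\frac1r-\frac1{|t|}\Big)\psi\psi_r\,dr,
\quad\text{hence}\quad
\int_0^{|t|}\frac{\psi^2}{r^2}\,dr\le\frac4{t^2}\int_0^{|t|}(|t|-r)^2\psi_r^2\,dr .
\]
For fixed $r$ and $\omega$, the identity $\int_0^r\psi^2dt=r\psi|_{t=0}^2+2\int_0^r(r-t)\psi\psi_t\,dt$ and its mirror image give
\[
\int_{-r}^r\psi^2\,dt\le4r\,\psi|_{t=0}^2+4\int_{-r}^r(r-|t|)^2\psi_t^2\,dt .
\]
We use the first inequality where $r\le|t|$ and the second where $|t|\le r$.
Since $\lambda$ is comparable to $\max(|t|,r)$, \eqref{eq:Gamma} shows that the third term contributes at most
\[
C\iint\lambda^{-3}\,\Gamma\,dr\,dt+C\int\frac{v(0,x)^2}{|x|^2}\,dx .
\]
Now \eqref{eq:GammaInt} and Hardy's inequality prove \eqref{eq:Mor1}.

c)
Put $\Theta:=\lambda^2m-2tr\pi=(t-r)^2P_--(t+r)^2P_++2trW$.
Then $|\Theta|\le\Gamma$ and $\Theta(t,0)=0$.
By \eqref{eq:balance},
\[
|\partial_t\Gamma+\partial_r\Theta|=2|t|Z\le C\,\Gamma/\lambda .
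\]
Choose a Lipschitz function $\varphi(t,r)\ge0$ which equals $\lambda^{-2}$ on $A$, vanishes outside $A^*$, and satisfies $\varphi/\lambda+|\partial_t\varphi|+|\partial_r\varphi|\le C\lambda^{-3}$.
Integrating $\partial_t(\varphi\Gamma)+\partial_r(\varphi\Theta)$ over all times up to $t$ we get
\[
\int_0^\infty(\varphi\Gamma)(t,r)\,dr\le C\iint_{A^*}\lambda^{-3}\,\Gamma\,dr\,dt .
\]
In view of \eqref{eq:Gamma}, this implies \eqref{eq:Mor2}.
\end{proof}

\subsection{Cutting along Lipschitz hypersurfaces}
The next proof uses the cutoff construction of \cite[Sec.~4]{BT15}.
In our application the hypersurfaces are partly lightlike.

\begin{lem}\label{lem:cut}
There is a constant $c_0>0$ with the following property.
Let $0\le\tau_1\le\tau_2$ be bounded $1$-Lipschitz functions on $\R^3$ and let $\Omega=\{\tau_1(x)\le t<\tau_2(x)\}$.
If $v$ has energy at most $E$ and
\[
\eta:=\sup_t\int_{\{x\mid(t,x)\in\Omega\}}G(v)\,dx\le c_0E^{-9},
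\]
then $\int_\Omega v^8\,dz\le CE^4$.
\end{lem}

\begin{proof}
Let $\chi_i$ be the characteristic function of $\Omega_i:=\{0\le t<\tau_i(x)\}$.
Let $v_i$ be the solution on $t\ge0$ of the linear problem
\[
\Box v_i=-\chi_i\,G'(v),\qquad v_i[0]=v[0].
\]
Since $\tau_i$ is $1$-Lipschitz, $\Omega_i$ contains the causal past in $\{t\ge0\}$ of each of its points.
Thus $v_i=v$ on $\Omega_i$.
For $T>\sup\tau_2$ the linear energy identity gives
\begin{align*}
\tfrac12\|v_1[T]\|^2&=\tfrac12\|v[0]\|^2-\int_{\Omega_1}\partial_t\big(G(v)\big)\,dz\\
&=\tfrac12\|v[0]\|^2+\int G(v(0,x))\,dx-\int G(v(\tau_1(x),x))\,dx\le E .
\end{align*}
Let $h$ be the free wave with $h[T]=v_1[T]$.
The causal future of a point of $\Omega$ does not meet $\Omega_1$, so $v_1=h$ on $\Omega$.
Therefore $v=h+(v_2-v_1)$ on $\Omega$, where $v_2-v_1$ has zero initial data and source $-(\chi_2-\chi_1)G'(v)$.

From $|G'(s)|\le qG(s)/|s|$ and $|G'(s)|\le|s|^5$ we get $|G'(s)|\le CG(s)^{1/6}s^4$.
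By \eqref{eq:Strichartz} and H\"older's inequality, the continuous function $X(t):=\|(\chi_2-\chi_1)v\|_{L^4([0,t],L^{12})}$ satisfies
\[
X(t)\le CE^{1/2}+C\eta^{1/6}X(t)^4,\qquad X(0)=0 .
\]
If $c_0$ is small, then $\eta^{1/6}E^{3/2}$ is small and hence $X(T)\le2CE^{1/2}$.
Finally, $\int_\Omega v^8\,dz\le\|v\|_{L^\infty L^6}^4X(T)^4\le CE^4$.
\end{proof}

Put $E_0:=c_0^{1/10}$.
Taking $\tau_1=0$ and $\tau_2$ a large constant, and reversing time, we see that
\begin{equation}\label{eq:small}
M(E_0)\le C .
\end{equation}

\subsection{Changing the time function}
The integral of $v^8$ is the same in all inertial frames, whereas the energy is not.
Let $v\ne0$ be a classical solution with energy $E_v$ and momentum $\pp_v:=\int\partial_tv\,\na v\,dx$.
For every unit vector $n$,
\[
E_v+n\cdot\pp_v=\int\big(Q_n(\partial_tv,\na v)+G(v)\big)dx>0,
\]
because a nonzero solution with compactly supported data cannot have $\na v$ parallel to $n$ and $\partial_tv=-n\cdot\na v$ on a time slice.
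Hence $|\pp_v|<E_v$.

The composition of $v$ with a Lorentz transformation is again a classical solution.
Since the stress-energy tensor is divergence free and has spatially compact support, $(E_v,\pp_v)$ transforms as a covector.
Passing to the frame in which the momentum vanishes, we obtain
\begin{equation}\label{eq:mass}
\int_{\R^{1+3}}v^8\,dz\le M\Big(\sqrt{E_v^2-|\pp_v|^2}\Big).
\end{equation}

\begin{lem}\label{lem:shell}
There is a constant $C_1\ge1$ such that the following holds for $0<\delta\le2^{-16}$.
If $v$ has energy at most $E$ and $\int_{A_j^*}\DD/\lambda\,dz\le\delta E$, then
\[
\int_{A_j}v^8\,dz\le C\delta^{-1}M\big(C_1\delta^{1/8}E\big).
\]
\end{lem}

\begin{proof}
Put $\rho:=\delta^{1/4}$ and $\ell:=2^j\rho$.
Fix $z_1=(t_1,x_1)\in A_j$ and let $B\subset\R^3$ be the ball of radius $3\ell$ about $x_1$.
The cylinder $[t_1-\ell,t_1+\ell]\times B$ lies in $A_j^*$.
On it we have $2^{j-2}\le\lambda\le2^{j+2}$, and hence $|\nu-\nu(z_1)|\le C\rho$.
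By averaging we find $t_2$ with $|t_2-t_1|\le\ell$ and
\begin{equation}\label{eq:slice}
\int_B\DD(t_2,x)\,dx\le\frac{2^{j+2}\delta E}{2\ell}=2\rho^3E .
\end{equation}
Choose $\chi\in C_c^\infty(B)$ with $0\le\chi\le1$, with $\chi=1$ for $|x-x_1|\le2\ell$, and with $|\na\chi|\le2/\ell$.
On $B$ we have $|\na\chi|\le C/(\rho r)$.
Let $w$ be the classical solution with $w[t_2]=\chi\,v[t_2]$.
By finite propagation speed, $w=v$ on $\{|z-z_1|_1<\ell\}$.

At time $t_2$ we have $\na w=\chi Dv+b$ with $b=v(\na\chi-\chi x/r^2)$.
By \eqref{eq:slice},
\[
\int\big(|b|^2+v^2|\na\chi|^2\big)dx\le C\rho^{-2}\int_B\frac{v^2}{r^2}\,dx\le C\rho E .
\]
Since $G(\chi v)\le G(v)$, it follows that $E_w\le CE$.
The form $Q_\nu$ is nonnegative, so
\[
Q_\nu(\partial_tw,\na w)\le2\chi^2Q_\nu(\partial_tv,Dv)+|b|^2 .
\]
Using \eqref{eq:slice} again we get $\int(Q_\nu(\partial_tw,\na w)+G(w))\,dx\le C\rho E$.
Replacing $\nu$ by the constant vector $\nu(z_1)$ changes this integral by at most $C\rho E_w$.
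Thus
\[
E_w-|\pp_w|\le E_w+\nu(z_1)\cdot\pp_w\le C\rho E,
\qquad\text{and so}\qquad E_w^2-|\pp_w|^2\le C\rho E^2 .
\]
By \eqref{eq:mass}, the integral of $v^8$ over $\{|z-z_1|_1<\ell\}$ is at most $M(C_1\rho^{1/2}E)$.
The shell $A_j$ is covered by $C\rho^{-4}$ sets of this form.
\end{proof}

\subsection{Induction on the energy}

\begin{proof}[Proof of Theorem~\ref{thm:spacetime}]
a)
Put $M_k:=M(2^kE_0)$.
Let $k\ge1$ and let $v$ have energy at most $E:=2^kE_0$.
Fix any point $z_0$ and translate it to the origin.
By \eqref{eq:Mor1}, the numbers
\[
\delta_j:=\frac1E\int_{A_j^*}\frac{\DD}{\lambda}\,dz\qquad\text{satisfy}\qquad\sum_{j\in\Z}\delta_j\le C_2 .
\]
Fix $\bar\delta\in(0,2^{-16}]$ with $C_1\bar\delta^{1/8}\le\frac12$.
Put $\underline\delta:=c\,2^{-10k}$ with a small constant $c\le\bar\delta$.
We sort the indices $j$ into three groups.

\emph{Group 1:} $\delta_j>\bar\delta$.

There are at most $n:=\lceil C_2/\bar\delta\rceil$ such indices, and $n$ does not depend on $k$.
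We do not estimate these shells.

\emph{Group 2:} $\delta_j\le\underline\delta$.

At most $C_2/\underline\delta$ indices lie outside this group.
For any $J$, run through the indices of the group in $[-J,J]$ in increasing order.
Close a block of consecutive indices when the next index is missing or when the sum of its $\delta_j$ exceeds $\underline\delta$.
This produces at most $2C_2/\underline\delta+1$ blocks, each with sum at most $2\underline\delta$.

For a block $\{j,\dots,j'\}$, the right hand side of \eqref{eq:Mor2} is at most $2CE\underline\delta$.
This is at most $c_0E^{-9}$ if $c$ is small.
The part of $A_j\cup\dots\cup A_{j'}$ in $\{t\ge0\}$ is the set $\Omega$ of Lemma~\ref{lem:cut} for $\tau_1=(2^j-r)_+$ and $\tau_2=(2^{j'+1}-r)_+$.
The other part is its mirror image.
So each block contributes at most $CE^4$ to $\int v^8\,dz$.
Letting $J\to\infty$, we see that the whole group contributes at most $C2^{14k}$.

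\emph{Group 3:} $\underline\delta<\delta_j\le\bar\delta$.

Define $i=i(j)\ge1$ by $2^{-i-1}<C_1\delta_j^{1/8}\le2^{-i}$.
Then $\delta_j^{-1}\le C2^{8i}$, so a given value of $i$ occurs at most $C2^{8i}$ times.
By Lemma~\ref{lem:shell}, the shells with a given $i<k$ contribute at most $C2^{16i}M_{k-i}$.
There are at most $C_2/\underline\delta$ shells with $i\ge k$.
By Lemma~\ref{lem:shell} and \eqref{eq:small}, each of them contributes at most $C/\underline\delta$.

Altogether, for every centre $z_0$, the integral of $v^8$ over all but $n$ of the shells $z_0+A_j$ is at most
\[
C\Big(2^{20k}+\sum_{i=1}^{k-1}2^{16i}M_{k-i}\Big).
\]

b)
Apply Lemma~\ref{lem:measure} of the appendix to the restriction of the measure $v^8\,dz$ to an arbitrary compact set.
Exhausting $\R^{1+3}$ and taking the supremum over $v$, we get
\[
M_k\le C_3\Big(2^{20k}+\sum_{i=1}^{k-1}2^{16i}M_{k-i}\Big)
\]
with $C_3\ge1$ independent of $k$.
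Choose $\Xi$ so large that $C_32^{20}\le\Xi/2$ and $C_3\sum_{i\ge1}(2^{16}/\Xi)^i\le\frac12$.
By induction, $M_k\le\Xi^k$ for all $k\ge1$.
Thus $M(E)$ is bounded by a polynomial in $E$.

c)
Let $E\ge1$ and let $\eps>0$ be a small constant.
Divide $\R$ into at most $1+\eps^{-4}E^4M(E)$ intervals on each of which $\|v\|_{L^8L^8}^2\le\eps/E$.
We have $\|G'(v)\|_{L^1L^2}\le\|v\|_{L^8L^8}^2\|v\|_{L^4L^{12}}^3$.
By \eqref{eq:Strichartz}, the quantity $X=\|v\|_{L^3L^{18}}+\|v\|_{L^4L^{12}}$ satisfies
\[
X\le CE^{1/2}+C\eps E^{-1}X^3
\]
on every compact subinterval of one of these intervals.
By continuity, $X\le2CE^{1/2}$ on each of them.
Summation proves the theorem.
\end{proof}

\section{The stability estimate}

We now compare exact solutions of a tame equation with approximate ones.
It is essential that nothing is assumed about spacetime norms of the approximate solution.

\begin{thm}[Stability estimate]\label{thm:stability}
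There are constants $C$ and $N_1\ge1$, depending only on $q$, with the following property.
Let $G$ be $K$-tame, let $E>0$, and put
\[
\Lambda:=\exp\big(C(K+E)^{N_1}\big).
\]
Let $I$ be an interval containing $0$.
Suppose that $u[\cdot]:I\to\EE$ is weakly continuous, that $E_G(u[t])\le E$ for all $t\in I$, and that
\[
d:=\Box u+G'(u)\in L^1_\loc(I,H^{-\sigma}).
\]
Then for all $T\in I$ and all $b\in\EE$ with $E_G(b)\le E$,
\[
\|u[T]-\Phi^G_Tb\|_*\le\Lambda\Big(\|u[0]-b\|_*+\Big|\int_0^T\|d(t)\|_{H^{-\sigma}}\,dt\Big|\Big).
\]
\end{thm}

\begin{proof}
a)
First let $v$ and $\tilde v$ be exact solutions of energy at most $E$.
Their difference $y=\tilde v-v$ satisfies $\Box y+Vy=0$ with $V=\int_0^1G''(v+\kappa y)\,d\kappa$.
We have $|V|\le CK(v^4+\tilde v^4)$, and by H\"older's inequality
\[
\|\na V\|_{L^{3/2}}\le CKE^{1/2}\big(\|v\|_{L^{18}}^3+\|\tilde v\|_{L^{18}}^3\big).
\]
By Theorem~\ref{thm:spacetime}, $\int_\R\|\na V\|_{L^{3/2}}\,dt\le C(K+E)^{N_1}$ with $N_1=3N+2$.
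Now \eqref{eq:energy}, Lemma~\ref{lem:product} and Gr\"onwall's lemma give
\begin{equation}\label{eq:Lip}
\|\tilde v[t]-v[t]\|_*\le\Lambda\,\|\tilde v[t']-v[t']\|_*\qquad\text{for all }t,t'\in\R .
\end{equation}

b)
By a) it suffices to treat $b=u[0]$, and by time reversal we may assume $T>0$.
Let $h=T/n\le1$ and $t_k=kh$.
Let $v_k$ be the exact solution with $v_k[t_k]=u[t_k]$.
It has energy at most $E$.
We denote by $C'$ constants which may depend on $K$ and $E$ but not on $n$.

On $[t_k,t_{k+1}]$ the difference $y=u-v_k$ satisfies $\|y(t)\|_{L^6}\le C'$.
It also satisfies $\|y(t)\|_{L^2}\le C'h$, because $y(t_k)=0$ and $\partial_ty$ is bounded in $L^2$.
Define $\beta\in(3,4]$ by $1/p'=2/3+1/\beta$.
Interpolation gives $\|y(t)\|_{L^\beta}\le C'h^{1/4}$.
Hence
\[
\|G'(u)-G'(v_k)\|_{L^{p'}}\le CK\big(\|u\|_{L^6}^4+\|v_k\|_{L^6}^4\big)\|y\|_{L^\beta}\le C'h^{1/4}.
\]
Since $L^{p'}\subset H^{-\sigma}$ and $y[t_k]=0$, the estimate \eqref{eq:energy} yields
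\[
\|v_{k+1}[t_{k+1}]-v_k[t_{k+1}]\|_*=\|y[t_{k+1}]\|_*\le\int_{t_k}^{t_{k+1}}\|d\|_{H^{-\sigma}}\,dt+C'h^{5/4}.
\]
We transport this to time $T$ by \eqref{eq:Lip} and sum over $k$.
Since $v_n[T]=u[T]$ and $v_0[T]=\Phi^G_Tu[0]$, we obtain
\[
\|u[T]-\Phi_T^Gu[0]\|_*\le\Lambda\Big(\int_0^T\|d\|_{H^{-\sigma}}\,dt+C'Th^{1/4}\Big).
\]
Now let $n\to\infty$.
\end{proof}

We put
\[
\gamma(q):=\frac1{2N_1}.
\]
Given $F$ and $E$, let $\Lambda_R$ be the constant of Theorem~\ref{thm:stability} for $G=F_R$.
By Lemma~\ref{lem:trunc}, on any set of values $R\ge2$ on which $K(R)/(\log R)^{\gamma(q)}$ is bounded we have
\begin{equation}\label{eq:LambdaR}
\Lambda_R\le\exp\big(C\sqrt{\log R}\big),
\end{equation}
with $C$ independent of $R$.
This grows more slowly than any positive power of $R$.

\section{The Cauchy problem}

We can now prove that \eqref{eq:NLW} is well posed in the class of all weak solutions.

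\begin{thm}\label{thm:Cauchy}
Let $F$ be an admissible potential with
\begin{equation}\label{eq:H1}
\liminf_{R\to\infty}\frac{K(R)}{(\log R)^{\gamma(q)}}<\infty .
\end{equation}
Then the following hold.
\begin{enumerate}[(i)]
\item
For every $a\in\EE_F$ there is a weak solution $u$ of \eqref{eq:NLW} on $\R$ with $u[0]=a$.
Every weak solution with these data on an interval containing $0$ is a restriction of $u$.
\item
$E_F(u[t])=E_F(a)$ for all $t\in\R$.
\item
The map $\R\times\EE_F\to\EE_F$, $(t,a)\mapsto u[t]$, is continuous.
\end{enumerate}
\end{thm}

\begin{proof}
a)
Choose an increasing sequence $R_n\to\infty$ along which the quotient in \eqref{eq:H1} is bounded.
For every fixed $E$, \eqref{eq:LambdaR} shows that
\[
\eps_n:=\Lambda_{R_n}R_n^{-1/2}\longrightarrow0 .
\]
Let $R_n\le R'\le\infty$.
Let $u$ be a weak solution for the potential $F_{R'}$, on an interval containing $0$, with $E_{R'}(u[t])\le E$ throughout.
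Then $E_{R_n}(u[t])\le E$ as well.
By \eqref{eq:defect}, the error $d=\Box u+F_{R_n}'(u)=F_{R_n}'(u)-F_{R'}'(u)$ satisfies
\[
\|d(t)\|_{L^{p'}}\le C_FR_n^{-1/2}E^{1/p'} .
\]
For every $b$ with $E_{R_n}(b)\le E$, Theorem~\ref{thm:stability} therefore gives
\begin{equation}\label{eq:key}
\|u[t]-\Phi^{R_n}_tb\|_*\le\Lambda_{R_n}\|u[0]-b\|_*+C|t|\,\eps_n ,
\end{equation}
where $C$ depends only on $F$ and $E$.

b)
Let $u$ be any weak solution of \eqref{eq:NLW} with $u[0]=a$.
On a compact interval its energy is bounded by some $E$.
Taking $R'=\infty$ and $b=a$ in \eqref{eq:key}, we find
\begin{equation}\label{eq:limit}
u[t]=\lim_{n\to\infty}\Phi^{R_n}_ta\qquad\text{with respect to }\|\cdot\|_* .
\end{equation}
The right hand side depends only on $a$.
This proves uniqueness.

c)
As to existence, let $v_n[t]:=\Phi^{R_n}_ta$ and $E:=E_F(a)$.
Applying \eqref{eq:key} to $v_{n'}$ with $n'>n$ shows that $(v_n[t])$ is a Cauchy sequence for $\|\cdot\|_*$, locally uniformly in $t$.
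It is bounded in $\EE$.
Its limit $u[t]$ is therefore continuous for $\|\cdot\|_*$, and Lemma~\ref{lem:lsc} gives
\begin{equation}\label{eq:EnIneq}
E_F(u[t])\le E_F(a)\qquad\text{for all }t\in\R .
\end{equation}
The $v_n$ converge to $u$ in $L^2_\loc(\R^{1+3})$ and are bounded in $L^\infty L^6$.
For fixed $R$ the function $F_R'$ has cubic growth, so $F_R'(v_n)\to F_R'(u)$ in $L^1_\loc$.
By \eqref{eq:defect}, both $F_{R_n}'(v_n)-F_R'(v_n)$, for $R_n\ge R$, and $F'(u)-F_R'(u)$ are $O(R^{-1/2})$ in $L^\infty L^{p'}$, uniformly in $n$.
Hence $F_{R_n}'(v_n)\to F'(u)$ in $L^1_\loc$, and $u$ is a weak solution.

d)
By uniqueness, $u(t+\cdot)$ is the solution which c) produces from the data $u[t]$.
Applying \eqref{eq:EnIneq} to it at time $-t$ gives $E_F(a)\le E_F(u[t])$.
This proves (ii).

e)
Let $a_k\to a$ in $\EE_F$ and $t_k\to t$, and let $u_k$ be the corresponding solutions.
Using \eqref{eq:key} for $u_k$ and for $u$, both with $b=a$, we get
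\[
\|u_k[t_k]-u[t_k]\|_*\le\Lambda_{R_n}\|a_k-a\|_*+2C|t_k|\,\eps_n .
\]
Let first $k\to\infty$ and then $n\to\infty$.
It follows that $u_k[t_k]\to u[t]$ for $\|\cdot\|_*$, and hence weakly in $\EE$.
By (ii) the energies converge.
Lemma~\ref{lem:lsc} now gives convergence in $\EE_F$.
\end{proof}

Energy and momentum are also conserved locally.
Let $g$ be the Minkowski metric, with signature $(-+++)$.

\begin{cor}
Assume \eqref{eq:H1}.
For every weak solution $u$, the stress-energy tensor
\[
T=du\otimes du-\big(\tfrac12g(du,du)+F(u)\big)g
\]
is divergence free in the sense of distributions.
\end{cor}

\begin{proof}
We may assume that $u$ is defined on $\R$.
The stress-energy tensors of the solutions $v_n$ of the tame equations are divergence free, by approximation with classical solutions.
We have $E_{R_n}(v_n[t])=E_{R_n}(a)\to E_F(a)=E_F(u[t])$.
By \eqref{eq:limit} and Lemma~\ref{lem:lsc}, these tensors converge to $T$ in $L^1(\R^3)$ at each time.
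Their $L^1$-norms are bounded, so they also converge as distributions on $\R^{1+3}$.
\end{proof}

\begin{ex}\label{ex:log}
Let $F(0)=0$ and $F'(s)=s^5\log^\gamma(e+s^2)$ with $0\le\gamma\le\gamma(8)$.
On $(0,\infty)$ the function $F'(s)/s^5$ is nondecreasing and $F'(s)/s^7$ is nonincreasing.
Hence $6F\le sF'\le8F$, and $F$ is admissible for $q=8$.
Moreover, $K(R)\le C(\log R)^\gamma$ for $R\ge2$, so Theorem~\ref{thm:Cauchy} applies.
For $\gamma>0$ we have $F(s)/s^6\to\infty$.
\end{ex}

\begin{ex}\label{ex:power}
Let $q>6$ be arbitrary.
Let $k:\R\to[0,q-6]$ be smooth, zero on $(-\infty,0]$, with bounded first and second derivatives.
Put
\[
F(s)=s^6\phi(s),\qquad \phi(s)=\exp\int_0^{\log|s|}k(\xi)\,d\xi .
\]
Then $sF'=(6+k(\log|s|))F$, so $F$ is admissible, and $K(R)\le C\phi(R)$.
Let $k$ take the values $0$ and $q-6$ alternately, on intervals separated by transitions of length one.
If the lengths of these intervals grow fast enough, then \eqref{eq:H1} holds, while
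\[
\limsup_{s\to\infty}\frac{\log F(s)}{\log s}=q .
\]
\end{ex}

\section{The scattering problem}

If the logarithmic bound holds at all amplitudes, as in Example~\ref{ex:log}, then the approximation \eqref{eq:limit} is uniform in time.
This allows us to prescribe data at $t=\infty$.

\begin{thm}\label{thm:scattering}
Let $F$ be an admissible potential with $K(R)\le C(\log R)^{\gamma(q)}$ for all $R\ge2$.
For $a\in\EE_F$ let $u$ be the weak solution with $u[0]=a$.
Then there is an element $Sa\in\EE$ with
\[
\lim_{t\to\infty}\|u[t]-U(t)Sa\|=0 .
\]
The map $S:\EE_F\to\EE$ is a homeomorphism, and $\frac12\|Sa\|^2=E_F(a)$.

Moreover, for every $E>0$ and $0<\alpha<1$ there is a constant $C$ such that any two weak solutions of energy at most $E$ satisfy
\begin{equation}\label{eq:Hoelder}
\sup_{t\in\R}\|u[t]-\tilde u[t]\|_*\le C\|u[0]-\tilde u[0]\|_*^\alpha .
\end{equation}
\end{thm}

\begin{proof}
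We fix an energy bound $E$ and let $R$ run through the powers of $2$.
Constants may depend on $F$ and $E$, but not on $R$.
The bound \eqref{eq:LambdaR} now holds for all $R$.

a)
We begin with the truncated equation.
By Theorem~\ref{thm:spacetime} and interpolation with $L^\infty L^6$, its solutions lie in $L^5(\R,L^{10})$.
Thus $F_R'(v)\in L^1(\R,L^2)$, and
\[
S_Rc:=\lim_{t\to\infty}U(-t)\Phi_t^Rc
\]
exists in $\EE$ for every $c\in\EE$.
Free waves of finite energy tend to zero in $L^6$, so $\frac12\|S_Rc\|^2=E_R(c)$.

Given $b\in\EE$, the $L^5L^{10}$-norm of the corresponding free wave on $[T,\infty)$ is small for large $T$.
By \eqref{eq:Strichartz}, the equation
\[
v[t]=U(t)b+\int_t^\infty U(t-t')\big(0,F_R'(v(t'))\big)\,dt'
\]
can then be solved by contraction in $L^5([T,\infty),L^{10})$.
Hence $S_R$ is surjective.
Letting one of the two times in \eqref{eq:Lip} tend to infinity, we get
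\begin{equation}\label{eq:biLip}
\Lambda_R^{-1}\|c-\tilde c\|_*\le\|S_Rc-S_R\tilde c\|_*\le\Lambda_R\|c-\tilde c\|_*
\end{equation}
whenever $E_R(c),E_R(\tilde c)\le E$.
In particular, $S_R:\EE\to\EE$ is bijective.

b)
Next we compare two consecutive truncations.
Let $E_{2R}(c)\le E$ and $v[t]=\Phi^{2R}_tc$.
Put $\beta:=2+6/p'$, so that $\frac{15}2\le\beta<8$.
The error $d=F_R'(v)-F_{2R}'(v)$ vanishes where $|v|\le R/2$.
Hence
\[
|d|\le CK(2R)\,R^{5-\beta}|v|^\beta .
\]
Since $\frac1\beta+\frac3{\beta p'}=\frac12$, the space $L^\beta L^{\beta p'}$ lies between $L^3L^{18}$ and $L^\infty L^6$.
By Theorem~\ref{thm:spacetime}, $\|d\|_{L^1(\R,L^{p'})}$ is at most $CR^{-5/2}$ times a fixed power of $\log R$.
Theorem~\ref{thm:stability} and \eqref{eq:LambdaR} now give
\begin{equation}\label{eq:consecutive}
\sup_t\|\Phi^{2R}_tc-\Phi^R_tc\|_*\le CR^{-2},\qquad\text{and hence}\qquad\|S_{2R}c-S_Rc\|_*\le CR^{-2}.
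\end{equation}

c)
Let $E_F(a)\le E$.
Summing \eqref{eq:consecutive} and using \eqref{eq:limit}, we find
\begin{equation}\label{eq:uniform}
\sup_t\|u[t]-\Phi_t^Ra\|_*\le CR^{-2}.
\end{equation}
Moreover, $S_Ra$ converges for $\|\cdot\|_*$ to some $Sa\in\EE$, with
\begin{equation}\label{eq:S}
\|Sa-S_Ra\|_*\le CR^{-2},\qquad\tfrac12\|Sa\|^2\le E_F(a).
\end{equation}
Because \eqref{eq:uniform} is uniform in $t$, we have $U(-t)u[t]\to Sa$ for $\|\cdot\|_*$ as $t\to\infty$.

If also $E_F(\tilde a)\le E$, then \eqref{eq:Lip} and \eqref{eq:uniform} give
\[
\sup_t\|u[t]-\tilde u[t]\|_*\le\Lambda_R\|a-\tilde a\|_*+CR^{-2}.
\]
Choosing $R^{-2}$ comparable to $\|a-\tilde a\|_*$ proves \eqref{eq:Hoelder}.
From \eqref{eq:biLip} and \eqref{eq:S} we get
\[
\|a-\tilde a\|_*\le\Lambda_R\big(\|Sa-S\tilde a\|_*+CR^{-2}\big).
\]
Since $\Lambda_RR^{-2}\to0$, the map $S$ is injective.
On sets of bounded energy, both $S$ and its inverse are continuous for $\|\cdot\|_*$.

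d)
Let $b\in\EE$ with $\frac12\|b\|^2\le E$, and put $c_R:=S_R^{-1}b$.
Then $E_R(c_R)=\frac12\|b\|^2$ and $E_R(c_{2R})\le E$.
By \eqref{eq:biLip} and \eqref{eq:consecutive},
\[
\|c_{2R}-c_R\|_*\le\Lambda_R\|S_Rc_{2R}-S_{2R}c_{2R}\|_*\le CR^{-3/2}.
\]
So there is $a\in\EE$ with $\|c_R-a\|_*\le CR^{-3/2}$.
By Lemma~\ref{lem:lsc}, $E_F(a)\le\frac12\|b\|^2$.
Furthermore,
\[
\|S_Ra-b\|_*\le\Lambda_R\|a-c_R\|_*\longrightarrow0,
\]
which means $Sa=b$.
Thus $S$ is bijective.
Together with \eqref{eq:S} we obtain $\frac12\|Sa\|^2=E_F(a)$ for all $a\in\EE_F$.

e)
We know that $U(-t)u[t]\to Sa$ weakly, and that
\[
\tfrac12\|U(-t)u[t]\|^2\le E_F(a)=\tfrac12\|Sa\|^2 .
\]
Hence the convergence is strong.
Finally, $S$ and $S^{-1}$ preserve the energy and are continuous for $\|\cdot\|_*$ on sets of bounded energy.
Weak convergence together with convergence of the energies implies convergence in $\EE$ and, by Lemma~\ref{lem:lsc}, in $\EE_F$.
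So $S$ is a homeomorphism.
\end{proof}

\section*{Appendix. Measures on dyadic shells}

The following lemma allows us to ignore a bounded number of shells around each centre.
Balls are closed and refer to the norm $|\cdot|_1$ on $\R^{1+3}$.
Fix $L\ge2$ such that every ball can be covered by $L$ balls of one eighth of its radius.

\begin{lem}\label{lem:measure}
Let $\mu$ be a measure on $\R^{1+3}$ with bounded density and compact support.
Let $n$ be a positive integer and let $m\ge0$.
Suppose that for every $z_0$ there is a set $\mathcal B\subset\Z$ of at most $n$ elements such that
\[
\sum_{j\notin\mathcal B}\mu(z_0+A_j)\le m .
\]
Then $\mu(\R^{1+3})\le2L^{2n+1}m$.
\end{lem}

\begin{proof}
We may assume $\mu\ne0$.
Starting from the support $Y_0$ of $\mu$, we construct sets $Y_0\supset Y_1\supset\cdots$ of positive measure.
Let $j_k$ be the least integer such that some ball $B_k$ of radius $2^{j_k}$ satisfies $\mu(Y_{k-1}\cap B_k)\ge\mu(Y_{k-1})/L$.
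It exists because $\mu$ has compact support and bounded density.
Put $Y_k:=Y_{k-1}\cap B_k$.
Then $\mu(Y_k)\ge L^{-k}\mu(\R^{1+3})$.
Covering $B_k$ by $L$ smaller balls shows that $j_{k+1}\le j_k-3$.

Choose $z_0\in Y_{2n+1}$ and let $1\le k\le2n+1$.
The set $Y_k$ lies in the ball of radius $2^{j_k+1}$ about $z_0$.
By minimality of $j_{k+1}$, its part in the ball of radius $2^{j_{k+1}-1}$ about $z_0$ has measure less than $\mu(Y_k)/2$.
Hence
\[
\sum_{j=j_{k+1}-1}^{j_k+1}\mu(z_0+A_j)\ge\tfrac12\mu(Y_k)\ge\tfrac12L^{-2n-1}\mu(\R^{1+3}).
\]
The $n+1$ ranges of summation for $k=1,3,\dots,2n+1$ are pairwise disjoint.
One of them does not meet $\mathcal B$, and for this one the left hand side is at most $m$.
\end{proof}

\end{document}
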